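\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,braket}
\usepackage[margin=90pt]{geometry}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\fl}[1]{\|#1\|_{\mathrm{fl}}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\begin{document}

\title{\bf The large $N$ limit of random tensor models\\ exists beyond perturbation theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\hrule\bigskip

\begin{abstract}
We study real random tensors with $D\ge3$ indices of range $N$, whose law is a Gaussian measure perturbed by a polynomial in the trace invariants, with the standard scaling in $N$. The large $N$ limit of these models is well understood as a formal power series. As a limit of integrals, it has been established essentially only for quartic interactions at weak coupling.

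We prove that the free energy converges at \emph{all} values of the couplings. The limit is given by a variational formula over Gaussian measures, and the same formula governs the large deviations of the invariants. The result covers every stable melonic potential, and every stable potential whatsoever once an arbitrarily weak confining term is added. It follows that the normalized invariants in the action factorize for almost all couplings, and that the perturbative Gaussian solution is exact for a large class of melonic models. That solution is not correct in general: non-melonic interactions can condense, and no algorithm can approximate the limiting free energy of all melonic models.
\end{abstract}

\hrule\bigskip

\section{Introduction}

Random tensors \cite{RTM} extend random matrices to arrays with $D\ge 3$ indices, and their Feynman graphs encode triangulated spaces of dimension $D$. The theory is built around the \emph{melonic} large $N$ limit \cite{critical}. If a Gaussian tensor is perturbed by invariant polynomials with the standard scaling in $N$ \cite{uncoloring}, then only the melonic interactions contribute at leading order, and their sole effect is to change the variance of the Gaussian \cite{universality}. This statement describes the coefficients of a series which in general diverges at every finite $N$. The present paper is about the integrals themselves.

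\paragraph{Large $N$ factorization for random tensors.}
Another route to the melonic solution goes through the Schwinger--Dyson equations, which close once expectations of products are replaced by products of expectations \cite{BonzomSD}. Gurau, Joos and Sudakov \cite{GJS} showed that this replacement cannot be taken for granted, since it fails for most large invariants of a Gaussian tensor. Explicit counterexamples, and families for which factorization does hold, were subsequently found in \cite{BK,CCL}. For interacting models, Smith \cite{Smith} proved that melonic invariants factorize order by order in the couplings. These results leave open whether a given interacting measure has a large $N$ limit at all, and what that limit is.

\paragraph{Tensor integrals.}
Apart from models which reduce to one random matrix or to a radial integral, the rigorous answers come from constructive field theory. The large $N$ limit was established for quartic melonic interactions in \cite{beyond} and for all quartic interactions in \cite{DGR}, in both cases at weak coupling. For positive interactions of higher degree Borel--Le Roy summability is known \cite{LR}, but without the uniformity in $N$ needed for a limit. At finite coupling, tensor integrals have recently been studied by numerical bootstrap methods \cite{boot1,boot2}. For comparison, in the case of several random matrices the general large deviation analysis of \cite{BCG} gives upper and lower bounds with two different rate functions.

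\paragraph{The main contribution of this paper.}
We determine the large $N$ limit for interactions of arbitrary degree and arbitrary strength, with no convexity assumption. The answer is that the tensor is always Gaussian at leading order, provided one allows a non-zero mean $S$ and a covariance $K$ which is not a multiple of the identity. The pair $(S,K)$ is selected by minimizing the sum of an entropy and an energy. The perturbative solution is one competitor in this problem. We prove that it wins for a large class of models, and that it loses for others. The variational problem cannot be reduced to anything that an algorithm could solve in general.

The functional that we obtain has the form of a two-particle irreducible effective action, as derived formally for tensor models in \cite{2PI}. The proof follows the plan, familiar from random graphs \cite{CV,CD,Eldan}, of cutting the configuration space into few cells on which the potential is nearly constant. The new points are that such cells exist for all trace invariants, and that the value of an invariant on a cell can be read off from the mean and the covariance of the cell. We bound contractions by ordering their vertices, as in \cite{MNRS,MS}, and our estimate for $D=3$ is close in spirit to the bounds on crossing terms in \cite{BBvH}.

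All our results concern the leading order in $N$. Enhanced scalings, such as the one in \cite{CT}, are not treated. For non-melonic potentials we need a confining term, which we can remove only after $N\to\infty$.

\section{Notation and main theorem}

\paragraph{Tensors and trace invariants.}
Fix $D\ge3$ and let $T\in(\R^N)^{\otimes D}$, with Euclidean norm $|T|$. An \emph{edge $D$-colored graph} $\bM$ is a union of $D$ perfect matchings, one for each color, on $2n$ vertices. All such graphs are assumed to be connected. Place a tensor on each vertex and, for each edge of color $c$, identify and sum the $c$-th indices of its two ends. The result is denoted $\Tr_\bM$, or $\Tr_\bM(T)$ when all the tensors equal $T$. We set
\[
\tau_\bM(T)=\frac1N\Tr_\bM(T)\;.
\]

For a matrix, $\tr$ is the trace divided by the dimension, $\|\cdot\|$ is the operator norm and $\|\cdot\|_r$ is the unnormalized Schatten norm. For $\emptyset\ne I\subsetneq\{1,\dots,D\}$, the \emph{flattening} $T_I$ is the matrix whose rows are labelled by the indices of $T$ with colors in $I$ and whose columns are labelled by the others. We write
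\[
\rho_c=T_{\{c\}}T_{\{c\}}^t\;,\qquad \fl{T}=\max_I\|T_I\|\;,\qquad
U_p(T)=\frac1N\sum_I\Tr\big[(T_IT_I^t)^p\big]\;.
\]
Note that $|T|\le\sqrt N\,\fl T$, and that $U_p$ is a sum of invariants $\tau_\bM$.

\paragraph{Melonic graphs and twin pairs.}
The \emph{elementary melon} is the graph with two vertices. \emph{Melonic} graphs are obtained from it by repeatedly inserting, on some edge, two new vertices joined by $D-1$ edges.

A \emph{$2$-cut} is a partition of the vertices into two parts joined by exactly two edges, and a graph without $2$-cuts is \emph{prime}. Call two vertices equivalent if no $2$-cut separates them. An equivalence class with exactly two elements is a \emph{twin pair}. As we check in Section~\ref{sec:proof}, a melonic insertion creates one twin pair and preserves the other classes. Hence every vertex of a melonic graph lies in a twin pair.

\paragraph{Tensor models.}
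Let $\gamma_N$ be the law of a tensor with independent centered Gaussian entries of variance $N^{1-D}$. A \emph{potential} $V$ is a real polynomial in the $\tau_\bM$ with coefficients independent of $N$. Its \emph{degree} is its degree in $T$. The associated model is
\[
Z_N(V)=\int e^{-N^DV(T)}\,d\gamma_N(T)\;,\qquad
\Braket{f}=\frac1{Z_N(V)}\int f\,e^{-N^DV}\,d\gamma_N\;.
\]
For $V=\sum t_\bM\tau_\bM$ the action is $N^{D-1}\big(\frac12|T|^2+\sum t_\bM\Tr_\bM(T)\big)$, which is the standard scaling. We call $V$ \emph{stable} if it is bounded below uniformly in $N$ and $T$.

\begin{definition}[Admissible potentials]\label{def:adm}
A potential $V$ is \emph{admissible} in either of the following cases.
\begin{itemize}
\item[(i)] $V$ is stable and involves only melonic graphs.
\item[(ii)] $V=V_0+\kappa U_p$, where $\kappa>0$, the potential $V_0$ has degree at most $d$ for some $d\ge2$, the integer $p$ exceeds $16d$, and $V_0+\kappa'U_p$ is stable for some $\kappa'<\kappa$.
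\end{itemize}
\end{definition}

\paragraph{Profiles.}
The unknown in the variational problem is the mean and the covariance of a random tensor of arbitrary finite size.

\begin{definition}[Profiles]
A \emph{profile} of size $m\ge1$ is a pair $(S,K)$, where $S\in(\R^m)^{\otimes D}$ and $K$ is a symmetric positive definite operator on $(\R^m)^{\otimes D}$. Its \emph{entropy} is
\[
\cI(S,K)=\frac{|S|^2}{2m}+\frac12\tr\big(K-1-\log K\big)\;.
\]
To define $\tau_\bM(S,K)$, contract along $\bM$ with indices of range $m$. Put the factor
$S_aS_b+m^{1-D}K_{ab}$ on each twin pair, where $a,b$ are the multi-indices of its two vertices, put $S$ on every other vertex, and divide by $m$.
\end{definition}

For example, $\tau_\bM(S,K)=\tau_\bM(S)$ if $\bM$ is prime with at least four vertices. For $m=1$, $S=0$ and $K=x$, one gets $x^n$ if $\bM$ is melonic with $2n$ vertices. The profiles $(0,x)$ are the only ones that perturbation theory sees. We define $V(S,K)$ by substituting $\tau_\bM(S,K)$ for $\tau_\bM$, and we set
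\[
\Phi(S,K)=\cI(S,K)+V(S,K)\;,\qquad \cF(V)=\inf\Phi(S,K)\;,
\]
where the infimum runs over the profiles of all sizes.

\begin{theorem}[Main Theorem]\label{thm:main}
For every $D\ge3$ and every admissible potential $V$,
\[
\lim_{N\to\infty}-\frac1{N^D}\log Z_N(V)=\cF(V)\;.
\]
More precisely, let $\tau=(\tau_{\bM_1},\dots,\tau_{\bM_k})$, where the graphs $\bM_j$ are melonic in case (i) and have at most $d$ vertices in case (ii). For a Borel set $B\subset\R^k$, let $Z_N(V;B)$ be the integral $Z_N(V)$ restricted to $\tau(T)\in B$. Then, for every $\eta>0$,
\begin{align}
\limsup_{N\to\infty}\frac1{N^D}\log Z_N(V;B)&\le-\inf\big\{\Phi(S,K):\ \mathrm{dist}(\tau(S,K),B)<\eta\big\}\;,\label{eq:upper}\\
\liminf_{N\to\infty}\frac1{N^D}\log Z_N(V;B)&\ge-\inf\big\{\Phi(S,K):\ \tau(S,K)\in\mathrm{int}\,B\big\}\;.\label{eq:lower}
\end{align}
\end{theorem}

In case (i) one may take $S=0$. Indeed, replacing $(S,K)$ by
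\begin{equation}\label{eq:Kprime}
(0,K')\;,\qquad K'=K+m^{D-1}SS^t\;,
\end{equation}
does not change any melonic invariant and does not increase $\cI$.

If $V_0$ is any stable potential, case (ii) applies for all $\kappa>0$ and all large $p$. Since $0\le U_p(S,K)<\infty$ for each profile, $\cF(V_0+\kappa U_p)\to\cF(V_0)$ as $\kappa\downarrow0$. So the confining term leaves no trace when it is removed after $N\to\infty$.

\paragraph{Large $N$ factorization holds for almost all couplings.}
The first consequence replaces the factorization assumption by a theorem.

\begin{corollary}\label{cor:fact}
Suppose that $V_t=V+\sum_{j=1}^kt_j\tau_{\bM_j}$ is admissible for all $t$ in an open convex subset of $\R^k$. Then $t\mapsto\cF(V_t)$ is concave. At every point where it is differentiable, hence for almost every $t$,
\[
\lim_{N\to\infty}\Braket{\tau_{\bM_{j_1}}\cdots\tau_{\bM_{j_r}}}=\prod_{i=1}^r\frac{\partial\cF(V_t)}{\partial t_{j_i}}
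\qquad\text{for all }j_1,\dots,j_r\;.
\]
\end{corollary}

This is compatible with \cite{GJS}. The counterexamples found there tend to zero in the normalization $\tau_\bM$, so their failure to factorize occurs at a smaller scale.

\paragraph{Models for which the perturbative solution is exact.}
We define \emph{palindromic matrices of color $c$} recursively. They are the identity and the products $B_1\cdots B_r$ with $B_j=B_{r+1-j}$, in which each factor has the form $T_{\{c\}}\big(\bigotimes_{c'\ne c}Y_{c'}\big)T_{\{c\}}^t$ with $Y_{c'}$ palindromic of color $c'$. A melonic graph is \emph{palindromic} if its invariant is $\Tr(YY')$ for two palindromic matrices of the same color. Examples are the invariants $\Tr(\rho_c^n)$ of all degrees and all melonic graphs with at most eight vertices.\footnote{Write the invariant as $\Tr(B_1\cdots B_r)$ with $r$ maximal, where each $B_j$ is a twin pair with its insertions. If $r\le2$, no edge carries two factors in series. If $r\ge3$ and there are at most four twin pairs, all the $B_j$ but one equal $\rho_c$.}

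\begin{corollary}\label{cor:gauss}
Let $V=\sum_jt_j\tau_{\bM_j}$, with arbitrary $t_j\ge0$ and palindromic graphs $\bM_j$ on $2n_j$ vertices. Let $x>0$ solve $x+2\sum_jn_jt_jx^{n_j}=1$. Then $|T|^2/N\to x$ in probability, and
\[
\lim_{N\to\infty}-\frac1{N^D}\log Z_N(V)=\frac12(x-1-\log x)+\sum_jt_jx^{n_j}\;.
\]
\end{corollary}

\paragraph{The general case.}
Both $S$ and $K$ are needed in general. Let $\tau_{\rm tet}$ be the invariant of the complete graph on four vertices, for $D=3$. With the standard scaling, it does not contribute to the large $N$ limit at any order of perturbation theory.

\begin{corollary}\label{cor:cond}
Let $D=3$ and $p>64$. The potential $U_p-\lambda\tau_{\rm tet}$ is admissible for all real $\lambda$. Its limiting free energy is constant for $|\lambda|\le\frac12$ and tends to $-\infty$ as $\lambda\to+\infty$. In particular, the model has a phase transition.
\end{corollary}

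\begin{corollary}\label{cor:uncomp}
Let $D\ge3$. No algorithm takes as input an arbitrary stable potential $V=t_0+\sum_jt_j\tau_{\bM_j}$, with melonic graphs $\bM_j$ and rational coefficients, and returns $\lim N^{-D}\log Z_N(V)$ to within $1$.
\end{corollary}

Thus no bootstrap scheme can give converging two-sided bounds on the free energy of every melonic model.

\section{Proof of the main theorem}\label{sec:proof}

We first decompose each graph into prime pieces, and show that the pieces other than the elementary melon are insensitive to Gaussian noise. This lets us cut the space of tensors into $e^{o(N^D)}$ cells, each described by a profile, which gives~\eqref{eq:upper}. We then realize every profile by Gaussian tensors of large size, which gives~\eqref{eq:lower}. Constants $C$ never depend on $N$.

\paragraph{Decomposition along $2$-cuts.}
Each color is a perfect matching, so we have the following \emph{parity rule}: the number of edges of any given color leaving a vertex set $X$ has the parity of $|X|$. Since $D\ge3$, there are no bridges, and the two edges of a $2$-cut have the same color. There are no cut vertices either. Indeed, the edges from a component of $\bM-v$ to $v$ have distinct colors, so by parity they are all the $D$ edges at $v$.

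An \emph{open graph} is a pair $(\bM,e)$ with $e$ an oriented edge. Leaving the two indices at the ends of $e$ free defines a matrix $A_{\bM,e}$, whose trace is $\Tr_\bM$. To \emph{insert} $(\bM,e)$ on an edge $f$ of the same color in another graph, we cut both edges and reconnect them so that the contraction along $f$ passes through $A_{\bM,e}$.

Conversely, given a $2$-cut of $\bM$, close each side with a new edge. This gives two graphs $\bM',\bM''$ with new edges $e',e''$, and $\bM$ is the insertion of $(\bM'',e'')$ on $e'$. A cut of $\bM'$ extends to a cut of $\bM$ with the same number of edges, by placing $\bM''$ on the side of one end of $e'$. A cut of $\bM$ restricts to a cut of $\bM'$ with no more edges, because the ends of $e'$ are joined by a path through $\bM''$. Therefore the equivalence classes of $\bM$ are those of $\bM'$ together with those of $\bM''$.

\begin{lemma}\label{lem:dec}
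For every open graph $(\bM,e)$ one of the following holds.
\begin{itemize}
\item[(a)] The edge $e$ lies in a $2$-cut, and $A_{\bM,e}=A_{\bM',e'}A_{\bM'',e''}$ for two smaller open graphs.
\item[(b)] The graph $\bM$ is obtained from a prime graph $\bP$ containing $e$ by inserting smaller open graphs on some of the edges $f\ne e$.
\end{itemize}
If $\bM$ is melonic, then every prime graph arising in this recursion is the elementary melon.
\end{lemma}

\begin{proof}
If $e$ lies in a $2$-cut, (a) is clear. Otherwise we prove (b) by induction, the case of prime $\bM$ being trivial. Split $\bM$ along a $2$-cut, with $e$ in $\bM'$. Since cuts extend, $e$ lies in no $2$-cut of $\bM'$, so $\bM'$ has the form (b). Inserting $\bM''$ on $e'\ne e$ either adds an insertion or enlarges an existing one. The last claim holds because the vertex set of each such prime graph is an equivalence class of $\bM$.
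\end{proof}

Write $A_{\bP,e}(T;Y)$ for the matrix of $(\bP,e)$ with $T$ on all the vertices and a matrix $Y_f$ on each edge $f\neq e$. In case (b), let $A_f(T)$ be the matrix of the graph inserted on $f$, or the identity if there is none. Then
\[
A_{\bM,e}(T)=A_{\bP,e}\big(T;(A_f(T))_f\big)\;.
\]
For a profile, let $\hat A_{\bM,e}$ be the $m\times m$ matrix obtained by opening the contraction that defines $\tau_\bM(S,K)$, so that $\tr\hat A_{\bM,e}=\tau_\bM(S,K)$. These matrices multiply in case (a). In case (b), with $Y_f=\hat A_f$,
\begin{equation}\label{eq:hat}
\hat A_{\bM,e}=
\begin{cases}
S_{\{c\}}YS_{\{c\}}^t+m^{1-D}K[Y]&\text{if $\bP$ is the elementary melon,}\\
A_{\bP,e}(S;Y)&\text{otherwise.}
\end{cases}
\end{equation}
In the first line, $c$ is the color of $e$, $Y=\bigotimes_fY_f$ and $K[Y]_{ii'}=\sum_{j,j'}K_{(i,j),(i',j')}Y_{jj'}$. That line equals $\Exp\,A_{\bP,e}(T;Y)$ for any random tensor $T$ of size $m$ with mean $S$ and covariance $m^{1-D}K$.

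\paragraph{Norm bounds.}
We use the following fact \cite{LEC}. If a connected graph has no cut vertex and $st$ is an edge, the vertices can be ordered from $s$ to $t$ so that every other vertex has both an earlier and a later neighbor.

\begin{lemma}\label{lem:norm}
Place tensors $T_u$ with $\fl{T_u}\le1$ on the vertices of $\bM$. Then $\|A_{\bM,e}\|\le1$ for every edge $e$. Moreover, let $X$ be a proper subset of the vertices which induces a connected subgraph, and let $T_X$ be the tensor obtained by contracting the edges inside $X$. Then $|T_X|\le\sqrt N$.
\end{lemma}

\begin{proof}
Order the vertices between the two ends of $e$. Each vertex has both incoming and outgoing indices, counting the two free ones. Thus $A_{\bM,e}$ is a product of operators, each a flattening of some $T_u$ tensored with an identity. This proves the first bound.

For the second, merge all the vertices outside $X$ into one vertex $t$. The new graph has no cut vertex, because $X$ is connected and $\bM$ has none. Order it from a neighbor $s$ of $t$ to $t$. Then $T_X$ is the image of $T_s$ under a product of operators of norm at most $1$, and $|T_s|\le\sqrt N$.
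\end{proof}

A matrix $Y_f$ can be absorbed into the tensor at either end of $f$, which multiplies $\fl\cdot$ by at most $\|Y_f\|$. Suppose that $\bP$ has $k$ vertices, that $\fl T\le R$, and that $Y,Y'$ differ only on the edge $f$. Then
\begin{equation}\label{eq:cont}
\big\|A_{\bP,e}(T;Y)-A_{\bP,e}(T;Y')\big\|_1\le R^k\,\|Y_f-Y'_f\|_1\prod_{f'\ne e,f}\|Y_{f'}\|\;.
\end{equation}
To see this, place a test matrix of norm at most $1$ on $e$, open the graph at $f$ instead, and apply Lemma~\ref{lem:norm}.

\paragraph{A seminorm which ignores Gaussian noise.}
For a tensor $W$, set
\[
\|W\|_*=\sup\frac1N\big|\Tr_\bP\big|\;.
\]
The supremum runs over all prime graphs $\bP$ with at least four vertices, and over all ways of placing $W$ on one vertex $v$ and tensors with $\fl{T_u}\le1$ on the others. For such a graph with $k$ vertices, and for $\fl T,\fl S\le R$, we have
\begin{equation}\label{eq:swap}
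\big\|A_{\bP,e}(T;Y)-A_{\bP,e}(S;Y)\big\|_1\le kNR^{k-1}\,\|T-S\|_*\prod_{f\ne e}\|Y_f\|\;.
\end{equation}
Indeed, place a test matrix on $e$ and replace $T$ by $S$ one vertex at a time, absorbing each matrix into a vertex other than the one being replaced.

The next proposition is the key estimate. The tensors $T_u$ in the supremum may depend on $W$.

\begin{proposition}\label{prop:noise}
If $W$ has law $\gamma_N$, then $\Exp\|W\|_*\le CN^{-1/8}$.
\end{proposition}

\begin{proof}
Fix $\bP$, $v$ and the tensors $T_u$. We bound $|\Tr_\bP|$ by a quantity which depends only on $W$.

\emph{The case $D\ge4$.} For a vertex set $X$, let $\omega(X)$ be the number of edges between $v$ and $X$. We claim that $\bP-v$ can be partitioned into two connected sets $X,X'$ with $\omega(X),\omega(X')\ge2$.

Take a spanning tree of $\bP-v$. If deleting one of its edges gives such a partition, we are done. Otherwise every tree edge has a side with $\omega\le1$. Orient each tree edge away from that side and let $w$ be a sink. Then all the branches of the tree at $w$ have $\omega\le1$.

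The components of $\bP-\{v,w\}$ are unions of branches. Suppose that one of them has $\omega\ge2$. Inside it, grow a connected set $X$ one branch at a time until $\omega(X)=2$. The complement $X'$ consists of $w$ and the remaining branches, so it is connected, and $\omega(X')=D-2\ge2$.

Suppose instead that all the components have $\omega\le1$. Since $\bP$ is prime, $\omega(\{w\})\le D-2$, so two components have $\omega=1$. By the parity rule, such a component sends either one edge or $D-1$ edges to $w$. The first option gives a $2$-cut. The second cannot occur twice, as $2(D-1)>D$. This proves the claim.

Now $\Tr_\bP=\langle T_X,(W_I\otimes1)T_{X'}\rangle$ for a set $I$ with $2\le|I|\le D-2$. By Lemma~\ref{lem:norm},
\[
\|W\|_*\le\max_{2\le|I|\le D-2}\|W_I\|\;.
\]
An $a\times b$ standard Gaussian matrix has expected norm at most $\sqrt a+\sqrt b$. Hence each of these flattenings has $\Exp\|W_I\|\le2N^{-1/2}$.

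\emph{The case $D=3$.} The graph $\bP$ is cubic and $3$-edge-connected, hence simple and $3$-connected. Let $w$ be the neighbor of $v$ along color $1$. Let $a,b$ be the other neighbors of $v$, and $a',b'$ the other neighbors of $w$. The graph $\bP-\{v,w\}$ is connected.

It contains two disjoint paths, possibly trivial, from $\{a,b\}$ to $\{a',b'\}$. Otherwise, by Menger's theorem, a single vertex $z$ meets all such paths, and $\{v,z\}$ separates $w$ from a vertex of $\{a,b\}\setminus\{z\}$. Extend the two paths to a partition of $\bP-\{v,w\}$ into connected sets $X,X'$. Each of $v,w$ then has one edge to $X$ and one to $X'$.

Let $W_i$ and $H_i$ be the $N\times N$ slices of $W$ and $T_w$ with first index $i$, with rows facing $X$ and columns facing $X'$. Then
\[
\Tr_\bP=\langle T_X,(G\otimes1)T_{X'}\rangle\;,\qquad G=\sum_iW_i\otimes H_i\;.
\]
Split $G=G_1+G_2$ according to whether the singular values are at most $s$ or larger than $s$. Then $\|G_1\|\le s$ and $\|G_2\|_2\le\|G\|_4^2/s$. Apply Lemma~\ref{lem:norm} to $X$ and $X'$ for the first term, and to $X\cup X'$ for the second. This gives
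\[
|\Tr_\bP|\le sN+\sqrt N\,\|G\|_4^2/s\;,\qquad\text{hence}\qquad|\Tr_\bP|\le2N^{3/4}\|G\|_4
\]
after optimizing in $s$. By the Cauchy--Schwarz inequality,
\[
\|G\|_4^4=\sum_{i,j,k,l}\Tr(W_iW_j^tW_kW_l^t)\Tr(H_iH_j^tH_kH_l^t)\le\Tr_{\mathbf Q}(W)^{1/2}\Tr_{\mathbf Q}(T_w)^{1/2}\;,
\]
where $\mathbf Q$ is the cube, made of two squares with colors $2,3$ joined by four edges of color $1$. Lemma~\ref{lem:norm} gives $\Tr_{\mathbf Q}(T_w)\le N$, so
\[
\|W\|_*\le2N^{-1/8}\Tr_{\mathbf Q}(W)^{1/8}\;.
\]
Finally, the expectation under $\gamma_N$ of a connected non-melonic trace invariant is $O(1)$, by the Gaussian scaling bound \cite{universality}, \cite[Proposition 1]{GJS}. The cube has no multiple edge, so it is not melonic. Jensen's inequality completes the proof.
\end{proof}

\paragraph{Small cells are described by profiles.}
Let $\nu$ be an absolutely continuous probability measure on tensors of size $N$, with bounded support. Its \emph{profile} has size $m=N$, with $S$ the mean of $\nu$ and $K$ equal to $N^{D-1}$ times its covariance.

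\begin{proposition}\label{prop:count}
Let $R\ge1$, and let $\nu$ be carried by a set $\mathcal C\subset\{\fl T\le R\}$. Suppose that, for all $T,T'\in\mathcal C$ and all open graphs with at most $d$ vertices,
\begin{equation}\label{eq:cell}
\|A_{\bM,e}(T)-A_{\bM,e}(T')\|_1\le\epsilon N\;,\qquad\|T-T'\|_*\le\epsilon\;.
\end{equation}
Then, for all $T\in\mathcal C$ and all $\bM$ with $2n\le d$ vertices,
\[
|\tau_\bM(T)-\tau_\bM(S,K)|\le C\epsilon R^{2n}\;,
\]
where $C$ depends only on $D$ and $d$. For melonic $\bM$ the second condition in~\eqref{eq:cell} is not needed.
\end{proposition}

\begin{proof}
By convexity, $\fl S\le R$. Lemma~\ref{lem:norm} and the recursion~\eqref{eq:hat} show that both $A_{\bM,e}(T)$ and $\hat A_{\bM,e}$ have norm at most $R^{2n}$. Write $\approx$ for equality up to $C\epsilon R^{2n}N$ in trace norm. We prove by induction on $n$ that $A_{\bM,e}(T)\approx\hat A_{\bM,e}$ for all $T\in\mathcal C$.

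In case (a) of Lemma~\ref{lem:dec}, replace the two factors one after the other. In case (b), the induction hypothesis and~\eqref{eq:cont} give
\begin{equation}\label{eq:step}
A_{\bM,e}(T)\approx A_{\bP,e}\big(T;(\hat A_f)_f\big)\qquad\text{for all }T\in\mathcal C\;.
\end{equation}
If $\bP$ is the elementary melon, average~\eqref{eq:step} over $\nu$. The right-hand side becomes $\hat A_{\bM,e}$, and the left-hand side moves by at most $\epsilon N$, by the first condition in~\eqref{eq:cell}. If $\bP$ is not the elementary melon, the second condition gives $\|T-S\|_*\le\epsilon$. Then~\eqref{eq:swap} turns the right-hand side of~\eqref{eq:step} into $\hat A_{\bM,e}$.
\end{proof}

\paragraph{The upper bound.}
We prove~\eqref{eq:upper} in three steps. In case (i), let $d$ bound the degree of $V$ and the numbers of vertices of the $\bM_j$.

\emph{Step 1: a bounded region.} Set
\[
\begin{array}{llll}
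\text{case (i):}&\Omega=\{|T|\le N\}\;,&R=N\;,&\epsilon=N^{-d-1}\;,\\[2pt]
\text{case (ii):}&\Omega=\{U_p(T)\le N\}\;,&R=N^{1/p}\;,&\epsilon=N^{-1/16}\;.
\end{array}
\]
In both cases $\fl T\le R$ on $\Omega$, and $\epsilon R^d\to0$. The complement of $\Omega$ contributes at most $\exp(CN^D-N^{D+1}/C)$ to the integral. In case (i) this follows from stability and the tail of the $\chi^2$ distribution. In case (ii) it follows from $V\ge(\kappa-\kappa')U_p-C$. So we may restrict to $\Omega$.

\emph{Step 2: the cells.} There are finitely many open graphs with at most $d$ vertices, and on $\Omega$ the entries of their matrices are bounded by $R^d$. Partition $\Omega$ by rounding all these entries to precision $\epsilon/N$. This gives $\exp(O(N^2\log N))$ cells on which the first condition in~\eqref{eq:cell} holds. Their number is $e^{o(N^D)}$ because $D\ge3$.

In case (ii) we refine the partition using the dual Sudakov inequality \cite{PT}. It states that, for any seminorm on a Euclidean space, the Euclidean ball of radius $r$ can be covered by $\exp\big(Cr^2(\Exp\|\xi\|)^2/\epsilon^2\big)$ sets of diameter at most $\epsilon$ in that seminorm. Here $\xi$ is a standard Gaussian vector and $C$ is universal. Take $r=R\sqrt N$. Proposition~\ref{prop:noise} gives $\Exp\|\xi\|_*\le CN^{(D-1)/2-1/8}$, so the exponent is at most
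\[
CR^2N^{D-1/4}\epsilon^{-2}=CN^{D-1/8+2/p}=o(N^D)\;.
\]
We thus have $e^{o(N^D)}$ Borel cells on which both conditions in~\eqref{eq:cell} hold.

\emph{Step 3: the weight of a cell.} Let $\mathcal C$ be the intersection of a cell with $\{\tau(T)\in B\}$, and suppose that $z=\int_{\mathcal C}e^{-N^DV}d\gamma_N>0$. Let $\nu=z^{-1}1_{\mathcal C}\,e^{-N^DV}\gamma_N$, with profile $(S,K)$. Writing $H$ for relative entropy, we have
\[
-\log z=H(\nu\,|\,\gamma_N)+N^D\,\Exp_\nu V\;.
\]
Among all measures with a given mean and covariance, the Gaussian one minimizes $H(\,\cdot\,|\,\gamma_N)$. Therefore $H(\nu\,|\,\gamma_N)\ge N^D\cI(S,K)$.

By Proposition~\ref{prop:count}, $\tau(S,K)$ is within $o(1)$ of $B$. The same proposition gives $\Exp_\nu V=V(S,K)+o(1)$ in case (i), and $\Exp_\nu V_0=V_0(S,K)+o(1)$ in case (ii). All these errors are $O(\epsilon R^d)$, uniformly over the cells.

It remains to treat $U_p$, whose degree is too large for Proposition~\ref{prop:count}. Its terms with $|I|\in\{1,D-1\}$ are the melonic invariants $\tr\rho_c^p$, whose value on the profile is $\tr\big[(\Exp_\nu\rho_c)^p\big]$. Its other terms come from prime graphs, and their value is $N^{-1}\|S_I\|_{2p}^{2p}$. In both cases Jensen's inequality applies, so $\Exp_\nu U_p\ge U_p(S,K)$.

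Altogether, $-N^{-D}\log z\ge\Phi(S,K)-o(1)$. Summing over the $e^{o(N^D)}$ cells proves~\eqref{eq:upper}.

\paragraph{Every profile occurs at large $N$.}
Fix a profile $(S,K)$ of size $m$. Write $N=mL+r$ with $0\le r<m$, and $\R^N=(\R^m\otimes\R^L)\oplus\R^r$. Let $\Delta_L=\sum_{l=1}^Le_l^{\otimes D}$ be the diagonal tensor of size $L$. Set $S_N=S\otimes\Delta_L$, extended by zero. Let $K_N$ be $K\otimes1$ on $(\R^m\otimes\R^L)^{\otimes D}$ and the identity on the orthogonal complement. Let $\nu_N$ be the Gaussian measure with mean $S_N$ and covariance $N^{1-D}K_N$. Then
\begin{equation}\label{eq:ent}
H(\nu_N\,|\,\gamma_N)=\frac{N^{D-1}L}2|S|^2+\frac{L^D}2\Tr(K-1-\log K)=N^D\big(\cI(S,K)+o(1)\big)\;.
\end{equation}

\begin{proposition}\label{prop:real}
Under $\nu_N$, we have $\tau_\bM(T)\to\tau_\bM(S,K)$ in probability for every graph $\bM$.
\end{proposition}

\begin{proof}
Let $W=T-S_N$. Adding a suitable independent centered Gaussian to $W$ gives $\|K_N\|^{1/2}$ times a sample of $\gamma_N$. By Jensen's inequality, every seminorm of $W$ therefore has expectation at most $C$ times its expectation under $\gamma_N$. Thus $\Exp\|W\|_*\to0$ and $\Exp\fl W\le C$. Since $\fl{S_N}=\fl S$, the norm $\fl T$ is bounded in probability.

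For an $m\times m$ matrix $Y$, put $\overline Y=(Y\otimes1_L)\oplus0$. Write $\approx$ when a difference has trace norm $o(N)$ in probability; for example, $\overline{1}\approx1$. We show by induction that $A_{\bM,e}(T)\approx\overline{\hat A_{\bM,e}}$. Case (a) of Lemma~\ref{lem:dec} is immediate. In case (b), inequality~\eqref{eq:cont} gives
\[
A_{\bM,e}(T)\approx A_{\bP,e}\big(T;(\overline{Y_f})_f\big)\;,\qquad Y_f=\hat A_f\;.
\]

If $\bP$ is not the elementary melon, then~\eqref{eq:swap} lets us replace $T$ by $S_N$. The result is $\overline{A_{\bP,e}(S;Y)}$, because $\bP-e$ is connected and hence $A_{\bP,e}(\Delta_L)=1_L$.

If $\bP$ is the elementary melon, the matrix is $T_{\{c\}}\big(\bigotimes_f\overline{Y_f}\big)T_{\{c\}}^t$. Each of its $N^2$ entries is a bounded bilinear form in two rows of $T_{\{c\}}$, and these rows have bounded mean square norm. By the Gaussian Poincar\'e inequality, each entry has variance $O(N^{1-D})$. So the fluctuation of the matrix has bounded mean square Hilbert--Schmidt norm, and its expected trace norm is $O(\sqrt N)$. The mean has bounded norm, and outside its last $r$ rows and columns it equals
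\[
\big(S_{\{c\}}YS_{\{c\}}^t+(L/N)^{D-1}K[Y]\big)\otimes1_L\;.
\]
Since $L/N\to1/m$, this agrees with~\eqref{eq:hat} in the limit.
\end{proof}

\paragraph{The lower bound.}
Let $(S,K)$ be a profile with $\tau(S,K)\in\mathrm{int}\,B$, and let $\delta>0$. By Proposition~\ref{prop:real}, the event
\[
E=\{\tau(T)\in B,\ V(T)\le V(S,K)+\delta\}
\]
has $\nu_N(E)\to1$. The entropy inequality $-\nu_N(E)\log\gamma_N(E)\le H(\nu_N\,|\,\gamma_N)+\log2$, together with~\eqref{eq:ent}, gives
\[
Z_N(V;B)\ge\gamma_N(E)\,e^{-N^D(V(S,K)+\delta)}\ge e^{-N^D(\Phi(S,K)+\delta+o(1))}\;.
\]
This proves~\eqref{eq:lower}. Proposition~\ref{prop:real} also shows that $V(S,K)\ge\inf_{N,T}V(T)$, so $\cF(V)$ is finite. Taking $B=\R^k$ completes the proof of Theorem~\ref{thm:main}.\qed

\section{Proof of the corollaries}

\paragraph{Factorization.}
The function $\cF(V_t)$ is an infimum of affine functions of $t$, so it is concave. Fix a point of differentiability and an index $j$, and let $y=\partial\cF(V_t)/\partial t_j$. For small $s$ of either sign, Theorem~\ref{thm:main} gives
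\[
\lim_{N\to\infty}\frac1{N^D}\log\Braket{e^{-sN^D(\tau_{\bM_j}-y)}}=\cF(V_t)-\cF(V_t+s\tau_{\bM_j})+sy=o(s)\;.
\]
By Markov's inequality, $\tau_{\bM_j}\to y$ in probability. By Jensen's inequality, $\Braket{e^{-s\tau_{\bM_j}}}$ stays bounded for small $s$ of either sign. Hence the convergence holds in every $L^q$, which proves Corollary~\ref{cor:fact}.\qed

\paragraph{Palindromic interactions.}
Palindromic matrices are positive semidefinite, so $V\ge0$ and case (i) applies. Given a profile, pass to $(0,K')$ as in~\eqref{eq:Kprime}, and set $z=\exp(\tr\log K')$.

For positive definite $Y$, the matrix $m^{1-D}K'[Y]\otimes1$ is the average of the conjugates of $(1\otimes Y^{1/2})K'(1\otimes Y^{1/2})$ under the orthogonal group of $\R^{m^{D-1}}$. Since $\log\det$ is concave,
\[
\tr\log\big(m^{1-D}K'[Y]\big)\ge\log z+\tr\log Y\;.
\]
Moreover, $\tr\log$ is additive over tensor products, and determinants are multiplicative. By induction, the value $\hat Y$ of a palindromic matrix of degree $2n$ is positive definite and satisfies $\tr\log\hat Y\ge n\log z$. The inequality between arithmetic and geometric means, applied to $\hat Y^{1/2}\hat Y'\hat Y^{1/2}$, now gives $\tau_{\bM_j}(0,K')\ge z^{n_j}$. Hence
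\[
\Phi(S,K)\ge\phi(z)+\frac12(\tr K'-z)\;,\qquad\phi(z)=\frac12(z-1-\log z)+\sum_jt_jz^{n_j}\;,
\]
and $\tr K'\ge z$. The function $\phi$ is strictly convex, with its minimum at $x$. The profile $(0,x)$ of size one attains $\phi(x)$, so $\cF(V)=\phi(x)$.

Finally, $\tr K'$ is the value of $|T|^2/N$ on the profile. If it is at distance at least $\eta$ from $x$, the last display shows that $\Phi(S,K)-\cF(V)$ is bounded below by a positive constant depending on $\eta$. Then~\eqref{eq:upper} gives the convergence in probability, which proves Corollary~\ref{cor:gauss}.\qed

\paragraph{Condensation.}
With $G_{bc,b'c'}=\sum_aT_{abc}T_{ab'c'}$, we have
\[
N|\tau_{\rm tet}|=\Big|\sum G_{bc,b'c'}G_{bc',b'c}\Big|\le\|G\|_2^2=\Tr\rho_1^2\;.
\]
So the potential is admissible, with $d=4$. For a profile, put $\sigma=S_{\{1\}}S_{\{1\}}^t$. The tetrahedron is prime, so $|\tau_{\rm tet}(S,K)|\le\tr\sigma^2$. Using $\Tr(A+A')^p\ge\Tr A^p+\Tr A'^p$ for positive semidefinite matrices, we get
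\[
\Phi(S,K)\ge\Phi(0,K)+\tr\Big(\frac12\sigma-|\lambda|\sigma^2+\sigma^p\Big)\;.
\]
The last term is non-negative for $|\lambda|\le\frac12$, and $\Phi(0,K)$ does not depend on $\lambda$. On the other hand, the profile $S=K=1$ of size one gives $\cF\le\frac12+6\cdot2^p-\lambda$. This proves Corollary~\ref{cor:cond}.\qed

\paragraph{A free energy which cannot be computed.}
We use the theorem $\mathrm{MIP}^*=\mathrm{RE}$ \cite{MIP}, in the tracial form provided by the description of synchronous strategies in \cite{PSSTW}. From a Turing machine one can compute a finite set of questions $x$, a set $\{\pm1\}^\ell$ of answers, and rational weights $w\ge0$ with the following properties. For positive semidefinite matrices $E^x_a$ of any size with $\sum_aE^x_a=1$, the quantity
\[
\sum_{x,y,a,b}w(x,y,a,b)\tr(E^x_aE^y_b)
\]
is at most $1$. If the machine does not halt, it is at most $\frac12$. If the machine halts, it equals $1$ for some family of projections. Doubling the size, we may take these projections to be real.

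We first rewrite this as an unconstrained problem. Introduce symmetric matrix variables $X_0$ and $X_{x,i}$, for $1\le i\le\ell$, and set
\[
E^x_a=\sum_{s=\pm1}\Pi^x_{s,a}(\Pi^x_{s,a})^t\;,\qquad
\Pi^x_{s,a}=\frac{1+sX_0}2\prod_{i=1}^\ell\frac{1+sa_iX_{x,i}}2\;.
\]
The quantity above becomes $\tr P(X)$ for a rational noncommutative polynomial $P$. If all the variables are involutions, then $\sum_aE^x_a=1$, so the two upper bounds apply. If the machine halts, take the projections $F^x_a$ which achieve the value $1$, and let $J=\mathrm{diag}(1,-1)$. Then $X_0=1\otimes J$ and $X_{x,i}=\big(\sum_aa_iF^x_a\big)\otimes J$ are \emph{traceless} involutions with $\tr P(X)=1$.

Rename the variables $X_1,\dots,X_k$. Let $q\ge\deg P$ be even, and let $h$ be the sum of the absolute values of the coefficients of $P$. For arbitrary symmetric $X_j$, put $u^q=\sum_j\tr(X_j^2-1)^q$ with $u\ge0$. We have $|y-\mathrm{sgn}\,y|\le|y^2-1|$ for real $y$, with $\mathrm{sgn}\,0=1$. So H\"older's inequality gives
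\[
|\tr P(X)-\tr P(\mathrm{sgn}\,X)|\le h\big((1+u)^q-1\big)\le\tfrac18+\Lambda u^q
\]
for a computable integer $\Lambda$. Set $P'=\Lambda\sum_j(X_j^2-1)^q-P$. On all symmetric matrices we have $\tr P'\ge-\frac98$, and $\tr P'\ge-\frac58$ if the machine does not halt. If it halts, then $\tr P'=-1$ on some traceless involutions.

We now turn $P'$ into a tensor potential. Let $f_j$ be rational polynomials with $f_j(l+1)=k\delta_{jl}$ for $1\le j,l\le k$. Define
\[
B_j=T_{\{1\}}\big(f_j(\rho_2)\otimes1\big)T_{\{1\}}^t-(j+1)\;,\qquad
V(T)=8(k+1)\,\tr P'(B_1,\dots,B_k)\;,
\]
where $f_j(\rho_2)$ acts on the index of color $2$. The $B_j$ are symmetric, so $V$ is stable. It is a constant plus a rational combination of melonic invariants. If the machine does not halt, then $V\ge-5(k+1)$, and therefore $\cF(V)\ge-5(k+1)$.

If the machine halts, take traceless involutions $X_l$ with $\tr P'(X)=-1$. After tensoring with an identity, their size $m$ is divisible by $k$. Choose orthogonal projections $Q_1,\dots,Q_k$ on $\R^m$ which sum to $1$ and have $\tr Q_l=1/k$. Consider the profile
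\[
S=0\;,\qquad K=\sum_{l=1}^k(l+1+X_l)\otimes Q_l\otimes1\;.
\]
By~\eqref{eq:hat}, $\hat\rho_2=\sum_l(l+1)Q_l$, and hence $\hat B_j=X_j$. Since $1\le K\le k+2$, the entropy is at most $(k+1)/2$. Thus
\[
\cF(V)\le-8(k+1)+\tfrac12(k+1)\;.
\]
The two cases are separated by a gap of at least $5$. By Theorem~\ref{thm:main}, an algorithm as in Corollary~\ref{cor:uncomp} would decide the halting problem.\qed

\end{document}
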